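\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\WR}{\mathsf{WR}}
\newcommand{\bwr}{\underline{\mathsf{WR}}}
\newcommand{\PR}{\mathsf{PR}}
\newcommand{\bpr}{\underline{\mathsf{PR}}}
\newcommand{\TR}{\mathsf{R}}
\newcommand{\btr}{\underline{\mathsf{R}}}
\newcommand{\bKc}{\underline{\mathsf{Kc}}}
\newcommand{\Det}{\mathrm{det}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\trace}{\operatorname{trace}}
\newcommand{\Imm}{\operatorname{Imm}}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
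\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}

\title{Waring rank of the determinant and the\\ exponent of matrix multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Waring rank and the tensor rank of the $n\times n$ determinant are known to lie between $2^{\Omega(n)}$ and $n^{(1-o(1))n}$. We lower the exponent of the upper bound and show that a single exponent governs the problem, with or without approximations.

1. Both ranks are at most $n^{((\omega-1)/2+o(1))n}$, where $\omega$ is the exponent of matrix multiplication. This is less than $n^{0.686n}$ for large $n$, and it is $\sqrt{n!}\cdot n^{o(n)}$ if $\omega=2$. The method also bounds the rank of every immanant by $n^{0.749n}$.

2. We deborder the determinant. There is a constant $\delta$ such that its Waring rank, tensor rank and product rank, their border versions, and its border Kumar complexity are all $n^{(\delta+o(1))n}$. Consequently $\omega\ge 1+2\delta$.
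\end{abstract}

\noindent{\footnotesize\emph{2020 Math.\ Subj.\ Class.}: 68Q17, 15A15, 15A69, 14N07}

\section{Introduction}\label{sec:intro}

For a form $f$ of degree $d$ over $\bbC$, the \emph{Waring rank} $\WR(f)$ counts the summands in a shortest expression of $f$ as a sum of $d$-th powers of linear forms. Allowing arbitrary products of $d$ linear forms gives the \emph{product rank} $\PR(f)$, which is the top fan-in of homogeneous depth-3 circuits for $f$. If $f$ is linear in each of the rows $\x_1,\dots,\x_d$ of a matrix of variables, its \emph{tensor rank} $\TR(f)$ is defined using only products $\ell_1(\x_1)\cdots\ell_d(\x_d)$. The \emph{border} versions $\bwr$, $\bpr$, $\btr$ allow $f$ to be a limit of such sums.

Dutta, Gesmundo, Ikenmeyer, Jindal and Lysikov \cite{DGIJL22} studied one more measure, which originates in the work of Kumar \cite{Kum20}. The \emph{border Kumar complexity} $\bKc(f)$ is the least $m$ for which $f$ is a limit of polynomials $\alpha\big(\prod_{i=1}^m(1+\ell_i)-1\big)$ with scalars $\alpha$ and linear forms $\ell_i$. They proved that
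\begin{equation}\label{eq:kumar}
\bwr(f)\ \le\ \bKc(f)\ \le\ \deg(f)\cdot\bwr(f)
\end{equation}
whenever $f$ is not a product of linear forms. Their work pursues two goals for these models: lower bounds, and \emph{debordering}, that is, the removal of limits at small cost.

The determinant $\Det_n$ is a classical test case for both goals \cite{LT10}. For the permanent, Ryser's formula shows that all the measures above are $2^{\Theta(n)}$. For the determinant, the known lower bounds are also $2^{\Theta(n)}$, but the known upper bounds are close to the number of monomials. Asymptotically, the best one is $\TR(\Det_n)\le B_n$, due to Houston, Goucher and Johnston \cite{HGJ24}, where the Bell number $B_n$ is $n^{(1-o(1))n}$. Our main result saves a fixed power of $n!$.

Let $\rho_n$ be the tensor rank of the multiplication of $n\times n$ matrices, so that $\rho_n=n^{\omega+o(1)}$; see \cite[Ch.~15]{BCS97}. We use the bound $\omega<2.3714$ of \cite{ADVXXZ25}.

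\begin{theorem}[Upper bound for the determinant]\label{thm:main}
For even $n$,
\[
\PR(\Det_n)\le\binom{\rho_n+n/2-1}{n/2}.
\]
For all $n$, we have $\TR(\Det_n)\le\WR(\Det_n)\le n^{\left(\frac{\omega-1}{2}+o(1)\right)n}$. In particular, $\WR(\Det_n)\le n^{0.686n}$ for all sufficiently large $n$.
\end{theorem}

The schoolbook value $\omega=3$ gives back the exponent $1$ of the Leibniz formula. Every nontrivial bound on $\omega$ gives an exponent below $1$.

\subsection{Debordering the determinant}

Forbes \cite{For16} conjectured that Waring rank is polynomially bounded in border Waring rank and degree. The general debordering theorems \cite{DGIJL24,Shp25} are weaker than the Leibniz formula when applied to $\Det_n$. We prove that limits do not change the exponent of the determinant.

\begin{theorem}[The determinant exponent]\label{thm:exponent}
Let
\[
\delta:=\inf_{a\ge2}\ \frac{\ln\big(4^a\,\btr(\Det_a)\big)}{a\ln a}.
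\]
Each of $\WR$, $\bwr$, $\TR$, $\btr$, $\PR$, $\bpr$ and $\bKc$ takes the value $n^{(\delta+o(1))n}$ on $\Det_n$. In particular,
\[
\WR(\Det_n)\ \le\ n^{o(n)}\cdot\bwr(\Det_n).
\]
\end{theorem}

Thus $\delta$ behaves like $\omega$: a single approximate decomposition of a single determinant yields exact decompositions for all $n$. The two theorems together relate the two exponents.

\begin{corollary}\label{cor:omega}
We have $0\le\delta\le\frac{\omega-1}{2}$. Equivalently, for the second inequality,
\[
\omega\ \ge\ 1+2\lim_{n\to\infty}\frac{\ln\bKc(\Det_n)}{n\ln n}.
\]
A lower bound $n^{cn}$ with $c>\frac12$, for infinitely many $n$ and any one of the seven measures, would therefore prove $\omega>2$.
\end{corollary}

We do not decide whether $\delta>0$, and we do not prove Forbes's conjecture. The space of all partial derivatives of $\Det_n$ has dimension $\binom{2n}{n}$, so Theorem~\ref{thm:exponent} leaves two possibilities:
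\begin{itemize}
\item $\delta>0$. Then $\WR(\Det_n)=\bwr(\Det_n)^{1+o(1)}$, and both ranks are superpolynomial in the dimension of the space of partial derivatives.
\item $\delta=0$. Then the determinant is a sum of $n!^{\,o(1)}$ powers of linear forms.
\end{itemize}

\subsection{Upper bounds from symmetries}

The proof of Theorem~\ref{thm:main} is short. The determinant is a form of degree only $n/2$ in the entries of a matrix product. These entries lie in the span of $\rho_n$ products of two linear forms, and there are few monomials of degree $n/2$ in so few products. The argument needs only a symplectic symmetry, and it applies to every form that has one; see Theorem~\ref{thm:invariants}.

Symmetry under conjugation can be used as well. For a class function $\chi:\frakS_n\to\bbC$, let $\Imm_\chi=\sum_{\sigma}\chi(\sigma)\prod_i x_{i,\sigma(i)}$. This includes all immanants and the Hamiltonian cycle polynomial.

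\begin{theorem}[Immanants]\label{thm:immanants}
Uniformly over all class functions $\chi$ on $\frakS_n$,
\[
\TR(\Imm_\chi)\le\WR(\Imm_\chi)\le n^{\left(\frac{2\omega-1}{5}+o(1)\right)n}.
\]
For large $n$ this is at most $n^{0.749n}$.
\end{theorem}

When many minors are computed together, the exponent $\frac12$ is reached without any assumption on $\omega$. Expanding each $m\times m$ minor separately costs $m!$ terms per minor, and we reduce this to $m!^{1/2+o(1)}$.

\begin{theorem}[Maximal minors]\label{thm:minors}
Fix an integer $c\ge4$, let $m$ be even, and let $M=m^c$. All maximal minors of the generic $m\times M$ matrix lie in the span of
\[
\binom Mm\cdot m^{(1/2+o(1))m}
\]
products $\ell_1(\x_1)\cdots\ell_m(\x_m)$. In particular, this number bounds the rank of every alternating tensor in $\Lambda^m\bbC^M$.
\end{theorem}

Proposition~\ref{pro:barrier} shows that an exponent below $\frac12$ would require decompositions with superexponentially large coefficients.

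\subsection{Related work and context}

Lower bounds for the Waring rank of the determinant were proved by Landsberg and Teitler \cite{LT10}, Shafiei \cite{Sha15}, and Derksen and Teitler \cite{DT15}. All of them are $4^{n(1-o(1))}$. The partial derivative bound for homogeneous depth-3 circuits is due to Nisan and Wigderson \cite{NW97}.

On the side of upper bounds, Derksen \cite{Der16} showed $\TR(\Det_n)\le(5/6)^{\lfloor n/3\rfloor}n!$, and Johns and Teitler \cite{JT22} showed $\WR(\Det_n)\le n\cdot n!$. The formula of \cite{HGJ24} gives the Bell number bound, and it has only singly exponentially many terms in each fixed positive characteristic. The recent preprint \cite{JCK26} derives upper bounds from Glynn's formula. We know of no earlier bound of the form $n^{cn}$ with $c<1$ in characteristic zero. The depth-3 circuits of size $2^{O(\sqrt n\log n)}$ of \cite{GKKS16} are not homogeneous, and do not bound the measures considered here.

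Waring rank and $\omega$ have been connected before. Chiantini, Hauenstein, Ikenmeyer, Landsberg and Ottaviani \cite{CHILO18} express $\omega$ through the Waring rank of $\trace(X^3)$, and \cite{DGIJL22} restates this in terms of $\bKc$. Brand and Pratt \cite{BP21} use fast matrix multiplication to multiply in the apolar algebra of the determinant, which is a different problem from decomposing the determinant itself.

Several ingredients below are classical: the Pfaffian identity, the first fundamental theorem of invariant theory, and Bini's interpolation argument \cite{Bin80}. The factorization of permutations in Lemma~\ref{lem:self} is in the spirit of Clos switching networks. For a survey of debordering, see \cite{DL25}.

\section{Waring rank, product rank and tensor rank}\label{sec:compare}

In degree $n$, the three ranks agree up to a factor $2^{n-1}$, which is negligible on the scale $n^{\Theta(n)}$. We record this standard fact in the form that we need. For a form $g$ of degree $n$ in the rows $\x_1,\dots,\x_n$, write $[g]$ for its \emph{multilinear part}, the sum of the terms of $g$ that have degree one in every row.

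\begin{lemma}\label{lem:compare}
For every such $g$, we have $\TR([g])\le\WR(g)\le2^{n-1}\PR(g)$. If $f=[f]$, then
\[
\PR(f)\le\TR(f)\le\WR(f)\le2^{n-1}\PR(f).
\]
The same inequalities hold for the border versions.
\end{lemma}

\begin{proof}
If $\ell=\ell_1(\x_1)+\dots+\ell_n(\x_n)$, then $[\ell^n]=n!\,\ell_1(\x_1)\cdots\ell_n(\x_n)$. Hence $\TR([g])\le\WR(g)$. Fischer's identity \cite{Fis94}
\[
2^{n-1}n!\,\ell_1\cdots\ell_n=\sum_{s_2,\dots,s_n\in\{\pm1\}}s_2\cdots s_n\,(\ell_1+s_2\ell_2+\dots+s_n\ell_n)^n
\]
gives $\WR(g)\le2^{n-1}\PR(g)$. The inequality $\PR(f)\le\TR(f)$ holds by definition. All of this passes to limits, because $g\mapsto[g]$ is continuous.
\end{proof}

Substituting linear forms in $\x_i$ for the entries of the $i$-th row does not increase tensor rank. Neither does substituting constants for an entire row. It follows that
\begin{equation}\label{eq:monotone}
\TR(\Det_n)\le\TR(\Det_{n+1}).
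\end{equation}

We will also count monomials.

\begin{lemma}\label{lem:count}
If $0\le k\le n\le N$, the number of monomials of degree $k$ in $N$ variables is
\[
\binom{N+k-1}{k}\le e^n\left(\frac{2N}{n}\right)^k.
\]
\end{lemma}

\begin{proof}
The binomial coefficient is at most $(2N)^k/k!$, and $n^k/k!\le e^n$.
\end{proof}

\section{Upper bounds from matrix multiplication}\label{sec:upper}

In this section we prove Theorems~\ref{thm:main}, \ref{thm:immanants} and \ref{thm:minors}. All three rest on the following observation.

\begin{proposition}\label{pro:key}
Let $P$ and $Q$ be matrices of linear forms, of sizes $n_1\times n_2$ and $n_2\times n_3$, and let $\rho$ be the tensor rank of matrix multiplication in this format. There are quadrics $p_1,\dots,p_\rho$, each a product of two linear forms, whose span contains all entries of $PQ$. Consequently, all forms of degree $k$ in the entries of $PQ$ lie in the span of $\binom{\rho+k-1}{k}$ products of $2k$ linear forms.
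\end{proposition}

\begin{proof}
A decomposition of the matrix multiplication tensor of length $\rho$ is an identity
\[
AB=\sum_{t=1}^\rho u_t(A)\,v_t(B)\,C_t,
\]
with linear forms $u_t,v_t$ and constant matrices $C_t$. Put $p_t=u_t(P)\,v_t(Q)$. A form of degree $k$ in the entries of $PQ$ is then a linear combination of the monomials of degree $k$ in $p_1,\dots,p_\rho$. Each of these monomials is a product of $2k$ linear forms.
\end{proof}

\subsection{The determinant}

For even $n$, let $J$ be the skew-symmetric block diagonal $n\times n$ matrix with blocks $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Its Pfaffian is $1$. The classical identity $\Pf(XAX^t)=\det(X)\Pf(A)$ therefore gives
\begin{equation}\label{eq:pf}
\det(X)=\Pf(XJX^t).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n$ be even. The Pfaffian is a form of degree $n/2$. By \eqref{eq:pf}, we can apply Proposition~\ref{pro:key} with $P=XJ$, $Q=X^t$ and $k=n/2$. This proves the bound on $\PR(\Det_n)$. Since $\rho_n\ge n^2$, Lemmas~\ref{lem:compare} and \ref{lem:count} give
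\[
\TR(\Det_n)\le\WR(\Det_n)\le2^{n-1}e^n\left(\frac{2\rho_n}{n}\right)^{n/2}=n^{\left(\frac{\omega-1}{2}+o(1)\right)n}.
\]
For odd $n$, Lemma~\ref{lem:compare} and \eqref{eq:monotone} give $\WR(\Det_n)\le2^{n-1}\TR(\Det_{n+1})$, and the same asymptotic bound follows. Finally, $(\omega-1)/2<0.6857$.
\end{proof}

The same bound can be deduced from the stabilizer alone.

\begin{theorem}\label{thm:invariants}
Let $f$ be a form of degree $2k$ on $n\times n$ matrices. Suppose that $f(Xg)=f(X)$ for all $g$ in the orthogonal group $\mathrm O_n$, or for all $g$ in the symplectic group $\mathrm{Sp}_n$ if $n$ is even. Then
\[
\WR(f)\le2^{2k-1}\binom{\rho_n+k-1}{k}.
\]
\end{theorem}

\begin{proof}
By the first fundamental theorem \cite[Thm.~5.2.2]{GW09}, the ring of invariants is generated by the entries of $XX^t$ in the first case and of $XJX^t$ in the second. So $f$ is a form of degree $k$ in these entries. Apply Proposition~\ref{pro:key} and Fischer's identity.
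\end{proof}

\subsection{Immanants}

For a partition $\lambda$ of $n$, let $T_\lambda=\prod_i\trace(X^{\lambda_i})$, where $X$ is the generic $n\times n$ matrix.

\begin{lemma}\label{lem:traces}
Uniformly in $\lambda$, we have $\PR(T_\lambda)\le n^{\left(\frac{2\omega-1}{5}+o(1)\right)n}$.
\end{lemma}

\begin{proof}
Let $k_1$ and $k_3$ be the numbers of parts of $\lambda$ equal to $1$ and to $3$, and let $k$ be the number of odd parts that are at least $5$. Put $q=\sum_{\lambda_i\ne1,3}\lfloor\lambda_i/2\rfloor$. Then $n=k_1+3k_3+2q+k$, and hence
\[
k_3+q\le\frac{n-k}{2},\qquad k\le\frac n5.
\]
Let $p_1,\dots,p_{\rho_n}$ be the quadrics that Proposition~\ref{pro:key} provides for $P=Q=X$. We treat the factors of $T_\lambda$ as follows.
\begin{itemize}
\item The factor $\trace(X)$ is a linear form.
\item The factor $\trace(X^3)=\trace(X^2\cdot X)$ equals $\sum_tp_t\ell_t$ for some linear forms $\ell_t$. Its $k_3$-th power is therefore a combination of the monomials of degree $k_3$ in the $\rho_n$ cubics $p_t\ell_t$.
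\item Every other factor is $\trace((X^2)^j)$ or $\trace((X^2)^jX)$. Their product is a combination of monomials of degree $q$ in the $p_t$, each multiplied by a monomial of degree $k$ in the entries of $X$.
\end{itemize}
By Lemma~\ref{lem:count},
\[
\PR(T_\lambda)\le e^{3n}\left(\frac{2\rho_n}{n}\right)^{k_3+q}(2n)^k\le n^{(\omega-1)\frac{n-k}{2}+k+o(n)}.
\]
The exponent is $\frac{\omega-1}{2}n+\frac{3-\omega}{2}k+o(n)$. Since $\omega\le3$ and $k\le n/5$, it is at most $\frac{2\omega-1}{5}n+o(n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:immanants}]
Let $\tau\in\frakS_n$ have cycle type $\lambda$. Expanding the traces gives
\[
T_\lambda=\sum_{\varphi:[n]\to[n]}\ \prod_{i=1}^n x_{\varphi(i),\,\varphi(\tau(i))}.
\]
A term has degree one in every row exactly when $\varphi$ is a bijection. In that case it is the monomial of the permutation $\varphi\tau\varphi^{-1}$. So $[T_\lambda]$ is a positive multiple of $\sum_\sigma\prod_ix_{i,\sigma(i)}$, where $\sigma$ runs over the conjugacy class of $\tau$.

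It follows that $\Imm_\chi$ is a linear combination of the forms $[T_\lambda]$, of which there are at most $2^n$. By Lemma~\ref{lem:compare},
\[
\WR(\Imm_\chi)\le2^{n-1}\,\TR(\Imm_\chi)\le2^{n-1}\cdot2^n\cdot2^{n-1}\max_\lambda\PR(T_\lambda).
\]
Now apply Lemma~\ref{lem:traces}, and note that $(2\omega-1)/5<0.7486$.
\end{proof}

\subsection{Maximal minors}

Here we use Coppersmith's theorem on rectangular matrix multiplication \cite{Cop97}: if $m\le M^{0.29}$, then the product of an $M\times m$ and an $m\times M$ matrix has tensor rank $M^{2+o(1)}$.

\begin{proof}[Proof of Theorem~\ref{thm:minors}]
Let $X$ be the generic $m\times M$ matrix, and let $X_S$ be its submatrix on a set $S$ of $m$ columns. By \eqref{eq:pf}, $\det(X_S)=\Pf(X_S^tJX_S)$. This is a form of degree $m/2$ in the entries of the $M\times M$ matrix $X^tJX$.

Apply Proposition~\ref{pro:key} with $P=X^tJ$ and $Q=X$. Since $M=m^c$ with $c\ge4$ fixed, we have $\rho=M^2m^{o(1)}$. By Lemma~\ref{lem:count} and the inequality $\binom Mm\ge(M/m)^m$, all the minors lie in the span of
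\[
e^m\left(\frac{2\rho}{m}\right)^{m/2}=M^m\,m^{-m/2+o(m)}\le\binom Mm\,m^{m/2+o(m)}
\]
products of $m$ linear forms. The minors are multilinear in the rows, so they also lie in the span of the multilinear parts of these products. By Lemma~\ref{lem:compare}, each multilinear part has tensor rank at most $2^{m-1}$.

Finally, the alternating tensors in $\Lambda^m\bbC^M$, viewed as multilinear forms, are exactly the linear combinations of the maximal minors.
\end{proof}

\subsection{The exponent one half}

The following is a variant of Derksen's computation of the nuclear norm of the determinant \cite{Der16}.

\begin{proposition}\label{pro:barrier}
Suppose that $\Det_n=\sum_{t=1}^rc_t\prod_{i=1}^n\ell_{t,i}(\x_i)$, where all coefficients of the $\ell_{t,i}$ have absolute value at most $1$. Then $\sum_t|c_t|\ge n!/n^{n/2}$. In particular, if $\max_t|c_t|\le n^{o(n)}$, then $r\ge n^{(1/2-o(1))n}$.
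\end{proposition}

\begin{proof}
Consider the linear functional that sends $\prod_ix_{i,\sigma(i)}$ to $\sgn(\sigma)$ for $\sigma\in\frakS_n$, and all other monomials to $0$. Applying it to both sides gives $n!=\sum_tc_t\det(Y_t)$, where the $i$-th row of $Y_t$ is the coefficient vector of $\ell_{t,i}$. By Hadamard's inequality, $|\det(Y_t)|\le n^{n/2}$.
\end{proof}

\section{Debordering: the determinant exponent}\label{sec:exponent}

In this section we prove Theorem~\ref{thm:exponent}. We write $\Det_a^{\otimes b}$ for the product of $b$ determinants of size $a$ in disjoint sets of variables. It is multilinear in $ab$ rows, and $\TR(\Det_a^{\otimes b})\le\TR(\Det_a)^b$. We first reduce a large determinant to such products. Then we remove the limits from these products by interpolation.

\subsection{A self-reduction}

Laplace expansion writes $\Det_{ab}$ as a sum of $(ab)!/a!^{\,b}$ copies of $\Det_a^{\otimes b}$. This sum enumerates all ways of distributing the columns, so it gains nothing from good decompositions of $\Det_b$. The next lemma replaces the enumeration by a decomposition of $\Det_b^{\otimes a}$.

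\begin{lemma}[Self-reduction]\label{lem:self}
For all $a,b\ge1$,
\[
\TR(\Det_{ab})\ \le\ 4^{ab}\cdot\TR(\Det_a^{\otimes b})\cdot\TR(\Det_b)^a.
\]
\end{lemma}

\begin{proof}
Let $n=ab$. Partition $[n]$ into $b$ intervals $I_1,\dots,I_b$ of size $a$, and also into $a$ intervals $K_1,\dots,K_a$ of size $b$. Let $G\le\frakS_n$ be the group of permutations that preserve every $I_s$, and let $H\le\frakS_n$ be the group of permutations that preserve every $K_t$.

A double coset $H\pi G$ is determined by the numbers $|\pi(I_s)\cap K_t|$. For each $s$, these are $a$ nonnegative integers with sum $a$. Hence the number of double cosets is at most $\binom{2a-1}{a}^b\le4^n$. Let $\Pi$ be a set of representatives.

Every element of $H\pi G$ can be written as $\beta\pi\alpha$, with $\beta\in H$ and $\alpha\in G$, in exactly $c_\pi=|H||G|/|H\pi G|$ ways. Since the sign is multiplicative,
\begin{equation}\label{eq:cosets}
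\Det_n=\sum_{\pi\in\Pi}\frac{\sgn(\pi)}{c_\pi}\,F_\pi,\qquad
F_\pi:=\sum_{\beta\in H}\sum_{\alpha\in G}\sgn(\beta)\sgn(\alpha)\prod_{i=1}^nx_{i,\beta\pi\alpha(i)}.
\end{equation}
It remains to show that $\TR(F_\pi)\le\TR(\Det_a^{\otimes b})\,\TR(\Det_b)^a$ for every $\pi$.

For $w\in\bbC^n$, write $\langle\x_i,w\rangle=\sum_jx_{ij}w_j$. For vectors $w^{(1)},\dots,w^{(n)}\in\bbC^n$, define
\begin{equation}\label{eq:psi}
\Psi\big(w^{(1)}\otimes\dots\otimes w^{(n)}\big):=\sum_{\alpha\in G}\sgn(\alpha)\prod_{i=1}^n\big\langle\x_i,w^{(\pi\alpha(i))}\big\rangle
=\prod_{s=1}^b\det\Big(\big\langle\x_i,w^{(\pi(j))}\big\rangle\Big)_{i,j\in I_s}.
\end{equation}
Each $\pi\alpha$ is a bijection, so this expression is linear in each $w^{(j)}$. Thus $\Psi$ extends to a linear map on $(\bbC^n)^{\otimes n}$.

The right-hand side of \eqref{eq:psi} is obtained from $\Det_a^{\otimes b}$ by substituting linear forms in $\x_i$ for the entries of the $i$-th row. So $\Psi$ maps every rank-one tensor to a form of tensor rank at most $\TR(\Det_a^{\otimes b})$.

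Let $e_1,\dots,e_n$ be the standard basis of $\bbC^n$, and put
\[
\Omega=\sum_{\beta\in H}\sgn(\beta)\,e_{\beta(1)}\otimes\dots\otimes e_{\beta(n)}.
\]
Comparing \eqref{eq:cosets} with \eqref{eq:psi} shows that $F_\pi=\Psi(\Omega)$. The tensor $\Omega$ is the tensor product of $a$ copies of the $b\times b$ determinant tensor, one for each interval $K_t$. Hence it is a sum of $\TR(\Det_b)^a$ rank-one tensors. Applying $\Psi$ to this sum gives the required bound on $\TR(F_\pi)$.
\end{proof}

\subsection{Removing the limit}

We use the algebraic description of limits. If $\Phi:\bbC^N\to\bbC^{N'}$ is a polynomial map and $y$ lies in the closure of its image, then there is a vector $\gamma(\eps)$ of Laurent polynomials with $\Phi(\gamma(\eps))\in y+\eps\,\bbC[\eps]^{N'}$. See \cite[Sec.~20.6]{BCS97}, and \cite{GSS19} for this formulation.

\begin{lemma}[Interpolation, after \cite{Bin80}]\label{lem:bini}
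Let $r=\btr(\Det_a)$. There is an integer $h\ge1$, depending only on $a$, such that $\TR(\Det_a^{\otimes b})\le(bh+1)\,r^b$ for all $b\ge1$.
\end{lemma}

\begin{proof}
Apply the statement above to the map that parametrizes sums of $r$ rank-one tensors. We obtain multilinear forms $E_1,\dots,E_h$ such that
\[
D(\eps)=\Det_a+\eps E_1+\dots+\eps^hE_h
\]
has tensor rank at most $r$ for every $\eps\ne0$. The product $D(\eps)^{\otimes b}$ is a polynomial of degree at most $bh$ in $\eps$, and its constant term is $\Det_a^{\otimes b}$. By Lagrange interpolation, the constant term is a linear combination of the values at $bh+1$ distinct nonzero points. Each of these values has tensor rank at most $r^b$.
\end{proof}

\begin{proposition}\label{pro:limsup}
For every $a\ge2$,
\[
\limsup_{n\to\infty}\frac{\ln\TR(\Det_n)}{n\ln n}\ \le\ \frac{\ln\big(4^a\,\btr(\Det_a)\big)}{a\ln a}.
\]
\end{proposition}

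\begin{proof}
Put $L(n)=\frac1n\ln\TR(\Det_n)$ and $\kappa=\frac1a\ln\big(4^a\,\btr(\Det_a)\big)$. Lemmas~\ref{lem:self} and \ref{lem:bini} give
\[
L(ab)\le L(b)+\kappa+\frac{\ln(bh+1)}{ab}\qquad\text{for all }b\ge1.
\]
The function $z\mapsto\ln(zh+1)/z$ is decreasing for $z>0$. Iterating $k$ times, we therefore obtain
\begin{equation}\label{eq:iterate}
L(a^kb)\le L(b)+k\kappa+C,\qquad C:=\sum_{j\ge0}\frac{\ln(a^jh+1)}{a^{j+1}}<\infty.
\end{equation}

Given a large $n$, let $k$ be maximal with $a^k\le n/\ln n$, and let $b=\lceil n/a^k\rceil$. Then
\[
n\le a^kb\le n\Big(1+\frac1{\ln n}\Big),\qquad b\le a\ln n+1,\qquad k\le\frac{\ln n}{\ln a}.
\]
The Leibniz formula gives $L(b)\le\ln b$. By \eqref{eq:monotone} and \eqref{eq:iterate},
\[
\ln\TR(\Det_n)\le a^kb\cdot L(a^kb)\le n\Big(1+\frac1{\ln n}\Big)\Big(\frac{\kappa\ln n}{\ln a}+\ln(a\ln n+1)+C\Big).
\]
Dividing by $n\ln n$ and letting $n\to\infty$ proves the claim.
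\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent} and Corollary~\ref{cor:omega}]
Taking the infimum over $a$ in Proposition~\ref{pro:limsup} gives $\TR(\Det_n)\le n^{(\delta+o(1))n}$. By the definition of $\delta$, we have $\btr(\Det_n)\ge4^{-n}n^{\delta n}$ for every $n\ge2$. Since $\btr\le\TR$, both quantities are $n^{(\delta+o(1))n}$.

By Lemma~\ref{lem:compare}, the measures $\WR$ and $\PR$ are within a factor $2^{n-1}$ of $\TR$, and $\bwr$ and $\bpr$ are within the same factor of $\btr$. The determinant is irreducible, so for $n\ge2$ the inequalities \eqref{eq:kumar} place $\bKc(\Det_n)$ within a factor $n$ of $\bwr(\Det_n)$. This proves the theorem.

Clearly $\delta\ge0$, and Theorem~\ref{thm:main} gives $\delta\le(\omega-1)/2$. This proves the corollary.
\end{proof}

\begin{remark}
Theorem~\ref{thm:exponent} gives a second proof that $\delta<1$, which does not use matrix multiplication. Indeed, $\TR(\Det_a)\le B_a$ by \cite{HGJ24}, and $4^aB_a<a^a$ for large $a$, because $B_a^{1/a}=o(a)$.
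\end{remark}

\end{document}
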